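\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem*{algorithm}{Algorithm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}

\title{Global weak solutions of the harmonic map flow\\ into arbitrary complete manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the harmonic map heat flow from any Riemannian manifold into any complete Riemannian manifold has a global weak solution, satisfying the energy inequality, for every initial map of finite energy.
The Chen--Struwe theorem for compact targets rests on a uniform small-energy regularity estimate, and that estimate is false for general complete targets.
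We replace it by a compactness theorem whose proof combines a potential estimate, a Coulomb gauge and a slowly varying cutoff in the target.
We also show that the limit points of the solution at large times are weakly harmonic and that, on a closed domain, it agrees with the classical solution while the latter exists.
\end{abstract}

\section{Introduction}

This paper studies the existence problem for the harmonic map heat flow when the target is not compact.
Let $(M,g)$ be a Riemannian manifold of dimension $n\ge2$, and let $N$ be a complete Riemannian manifold, realized isometrically as a closed subset of $\RR^\ell$.
For $u\colon M\times[0,\infty)\to N$ the flow reads
\[
(\mathrm{HMF};u_0)\qquad
\begin{cases}
\partial_tu=\pi(u)\Delta_gu&\text{in }M\times(0,\infty),\\
u|_{t=0}=u_0&\text{on }M,
\end{cases}
\]
where $\pi(y)$ is the orthogonal projection of $\RR^\ell$ onto $T_yN$.
It is the $L^2$-gradient flow of the Dirichlet energy
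\[
E(u):=\frac12\int_M|du|^2 .
\]
We do not require $M$ to be complete. If it is the interior of a manifold with boundary, the boundary values of $u_0$ are kept fixed.

Classical solutions can blow up in finite time \cite{ChenDing,CDY}, so a general existence theorem must concern weak solutions.
Chen and Struwe \cite{CS} proved such a theorem in 1989 for compact $N$.
To our knowledge, it has remained open whether global weak solutions exist for every complete $N$, even when $M$ is closed and $u_0$ is smooth.
Our goal is to show that they do.

\subsection{Noncompact targets in geometry}

Noncompact targets have been part of the subject since Eells and Sampson \cite{ES}.
Symmetric spaces of noncompact type, manifolds with cusps and warped products are familiar examples.
A general complete manifold need have no curvature bound, no lower bound on its injectivity radius and no nonconstant convex function.
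Finite-energy harmonic maps into it may be unbounded, even from a surface.
For instance, give $\mathbb C$ a complete conformal metric of finite area and regard the identity as a map defined almost everywhere on $S^2=\mathbb C\cup\{\infty\}$.

\subsection{Mathematical analysis}

The known global existence results are of two types.

Results of the first type exclude singularities by convexity.
Targets of nonpositive curvature were treated in \cite{ES,Hamilton} and, for complete noncompact domains, in \cite{LiTam,LiaoTam}.
Initial maps with values in a generalized regular ball can be handled in a similar way; see \cite{AlDawoud} and its references.
For $\mathrm{CAT}(0)$ targets, see \cite{Mayer} and the recent papers \cite{LSSW,ZZ}.

Results of the second type allow singularities and take the target compact.
Struwe \cite{Struwe85} treated two-dimensional domains, and Chen \cite{Chen} treated spheres.
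Chen and Struwe \cite{CS} obtained partially regular weak solutions for all compact targets, using the monotonicity formula of \cite{Struwe88}.
The Dirichlet problem was solved in \cite{ChenLin}.

Two difficulties prevent a direct extension to complete targets.
First, there is no energy threshold for regularity.
Let $N=\RR\times S^2$ carry the metric $dr^2+f(r)^2g_{S^2}$, where $f>0$ has critical points $r_j$ with $f(r_j)\to0$.
The maps $x\mapsto(r_j,x/|x|)$ on the unit ball of $\RR^3$ are singular stationary harmonic maps, and their energies tend to zero.

Second, exhausting $N$ by compact pieces does not reduce the problem to the compact case.
The constants degenerate along the exhaustion.
Moreover, bounded maps need not be dense in $H^1(M;N)$, as Bousquet, Ponce and Van Schaftingen showed \cite{BPV}.

\subsection{Time discretization and compactness}

We use De Giorgi's minimizing movement scheme \cite{AGS}, which is defined for every complete target.
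For sphere-valued flows, a time discretization of this kind was studied in \cite{BCGS}.
On a sphere the equation has a divergence form that survives weak limits.
In general one needs a compactness theorem for the elliptic equation.

For compact targets and two-dimensional domains, such a theorem is due to Bethuel \cite{BethuelPS}.
Freire, M\"uller and Struwe \cite{FMS} gave another proof using H\'elein's Coulomb frames \cite{Helein} and the duality of the Hardy space $\mathcal H^1$ with BMO.
Theirs is the earlier argument closest to ours.
In higher dimensions, compactness for stationary maps is usually deduced from the regularity theorems of Evans \cite{Evans} and Bethuel \cite{BethuelSing}.
See \cite{Lin}, and see \cite{NV} for maps with suitably controlled tension fields.
The example above shows that the uniform regularity estimate behind this route is not available to us.

\subsection{Contribution of this paper}

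There are three main results.

\subsubsection{Global existence}
For every $M$, every complete $N$ and every $u_0$ of finite energy, the scheme converges along a subsequence to a global weak solution with
\[
E(u(t))+\int_0^t\!\!\int_M|\partial_tu|^2\le E(u_0)\qquad(t\ge0).
\]
Every limit point of $u(t)$ as $t\to\infty$ is weakly harmonic (Theorem~\ref{thm:main}).

\subsubsection{Compactness without regularity}
Weak limits of stationary maps into $N$ with tension fields bounded in $L^2$ satisfy the limiting equation (Theorem~\ref{thm:compact}).
The proof has two main points.

First, the scaled energy on a ball of radius $s$ about $x$ is at most $Cw(x)/|\log s|$, where $w$ is the potential of an integrable function.
Hence the maps have uniformly vanishing mean oscillation outside sets of small capacity.

Second, we cut off the equation at a large distance $L$ in the target and then choose a Coulomb gauge.
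The gauge depends on the geometry of $N$ at that distance, over which we have no control.
However, it is an orthogonal matrix, so the cutoff error is $O(1/L)$ with a constant independent of that geometry.

\subsubsection{Consistency with classical solutions}
On a closed domain, a weak solution with the energy inequality coincides with the classical solution while the latter exists (Theorem~\ref{thm:ws}).
Our solutions therefore continue the classical flow past its first singular time.

\subsubsection{Advantages and limitations}
We assume nothing about curvature, injectivity radius, topology or symmetry, and the initial map may be unbounded.
The result extends the existence part of the Chen--Struwe theorem.
We do not prove an analogue of its partial regularity part.
Uniqueness of weak solutions fails in general, already for spheres \cite{Coron}.

\subsection{Organization of this paper}

Section~\ref{sec:prelim} fixes notation and defines weak solutions.
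Section~\ref{sec:scheme} introduces the scheme and derives its convergence from the compactness theorem, which is proved in Section~\ref{sec:compact}.
Section~\ref{sec:ws} compares weak and classical solutions.
Appendix~\ref{sec:bmo} contains a BMO estimate.

\section{Preliminaries}\label{sec:prelim}

All manifolds are smooth, connected and without boundary.
We write $\|\cdot\|$ for the norm of $L^2(M)$.
Integrals with no displayed measure are taken with respect to the Riemannian volume.
The space $H^1_0$ is the closure of $C_c^\infty(M;\RR^\ell)$ in $H^1(M;\RR^\ell)$.

\subsection{Complete submanifolds of Euclidean space}

Every complete Riemannian manifold has a smooth isometric embedding into some $\RR^\ell$ with closed image \cite{Mueller}.
We identify $N$ with such an image.
Compactly supported smooth functions and vector fields on $N$ then extend to compactly supported smooth maps on $\RR^\ell$, and we use such extensions without comment.

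For $L\ge1$ we fix $\chi_L\in C_c^\infty(\{y\in\RR^\ell:|y|<2L\})$ with
\begin{equation}\label{eq:chi}
0\le\chi_L\le1,\qquad \chi_L=1\ \text{ on }\{|y|\le L\},\qquad|\nabla\chi_L|\le2/L .
\end{equation}
Since $N$ is closed in $\RR^\ell$, the restriction of $\chi_L$ to $N$ has compact support.

A map $u\in H^1_{\rm loc}(M;\RR^\ell)$ belongs to $H^1_{\rm loc}(M;N)$ if $u\in N$ almost everywhere.
In that case $\pi(u)\,du=du$.
A field $\xi\colon M\to\RR^\ell$ is \emph{tangent along $u$} if $\pi(u)\xi=\xi$ almost everywhere.

\subsection{Tension fields and stationary maps}

\begin{definition}
Let $u\in H^1_{\rm loc}(M;N)$, and let $\tau\in L^2_{\rm loc}(M;\RR^\ell)$ be tangent along $u$.
We say that $u$ \emph{has tension} $\tau$ if
\begin{equation}\label{eq:weak}
\int_M\langle du,d\xi\rangle+\tau\cdot\xi=0
\end{equation}
for all $\xi=\phi X(u)$, where $\phi\in C_c^\infty(M)$ and $X$ is a smooth compactly supported vector field on $N$.
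If $\tau=0$, we call $u$ \emph{weakly harmonic}.
A map with tension $\tau$ is \emph{stationary} if
\begin{equation}\label{eq:stat}
\int_M|du|^2\Div Y-2\langle du\circ\nabla Y,du\rangle=2\int_M\tau\cdot du(Y)
\end{equation}
for all smooth compactly supported vector fields $Y$ on $M$.
\end{definition}

Only the tangential part of $d\xi$ enters \eqref{eq:weak}, so both identities are intrinsic.
The tension is uniquely determined by $u$.
The next lemma shows that nothing is lost by taking $X$ compactly supported.
In particular, for compact $N$ we recover the usual weak formulation.

\begin{lemma}\label{lem:test}
If $u$ has tension $\tau$, then \eqref{eq:weak} holds for every compactly supported $\xi\in H^1\cap L^\infty$ that is tangent along $u$.
\end{lemma}

\begin{proof}
By mollification and dominated convergence, $\phi$ may be any compactly supported function in $H^1\cap L^\infty$.
Let $(e_i)$ be the standard basis of $\RR^\ell$.
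Taking $\phi=\xi^i$ and $X=\chi_L\pi e_i$ and summing over $i$, we obtain \eqref{eq:weak} for $\chi_L(u)\xi$.
The term in which $\chi_L$ is differentiated is at most $2L^{-1}\|\xi\|_\infty\int_{\operatorname{supp}\xi}|du|^2$.
Let $L\to\infty$.
\end{proof}

\subsection{Weak harmonic map flows}

Fix $u_0\in H^1_{\rm loc}(M;N)$ with $E_0:=E(u_0)<\infty$, and set
\[
\cA:=\{v\in H^1_{\rm loc}(M;N):v-u_0\in H_0^1\}.
\]
For closed $M$ this is $H^1(M;N)$. For a bounded domain it imposes the Dirichlet condition.
By Rellich's theorem on compact subsets and the closedness of $N$, the set $\cA-u_0$ is weakly sequentially closed in $H_0^1$.

\begin{definition}
A map $u\colon[0,\infty)\to\cA$ is a \emph{weak solution of} $(\mathrm{HMF};u_0)$ if
\[
u-u_0\in L^\infty(0,T;H^1_0)\cap H^1(0,T;L^2)\quad\text{for every }T>0,
\]
if $u-u_0$ is continuous in $L^2$ and vanishes at $t=0$, and if $u(t)$ has tension $\partial_tu(t)$ for almost every $t$.
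It is \emph{dissipative} if
\begin{equation}\label{eq:EI}
E(u(t))+\int_0^t\|\partial_tu\|^2\,ds\le E_0\qquad\text{for all }t\ge0 .
\end{equation}
\end{definition}

A dissipative solution attains its initial value strongly.
Indeed, $du(t)\rightharpoonup du_0$ in $L^2$ as $t\downarrow0$, while $\|du(t)\|\le\|du_0\|$.

\section{Time-discrete scheme}\label{sec:scheme}

\subsection{Derivation}

For $f\in\cA$ and $s>0$, one implicit Euler step for $E$ is the problem
\[
(\mathrm{VP};s,f)\qquad\text{minimize }\ E(v)+\frac1{2s}\|v-f\|^2\ \text{ over }v\in\cA .
\]

\begin{algorithm}[$(\mathrm{MM};h,u_0)$: minimizing movements]
Given a step size $h>0$, define maps $u_h^j\in\cA$ as follows.
\begin{enumerate}
\item Set $u_h^0:=u_0$.
\item For $j\ge1$, let $u_h^j$ be any minimizer of $(\mathrm{VP};h,u_h^{j-1})$.
\end{enumerate}
\end{algorithm}

\begin{proposition}[Solvability of each step]\label{prop:step}
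The problem $(\mathrm{VP};s,f)$ has a minimizer.
Every minimizer $v$ is stationary with tension $\pi(v)(v-f)/s$.
\end{proposition}

\begin{proof}
Along a minimizing sequence, $v-u_0$ is bounded in $H_0^1$, so the direct method applies.

Let $\Psi_\varepsilon$ be the flow of a compactly supported vector field $X$ on $N$.
The maps $x\mapsto\Psi_{\varepsilon\phi(x)}(v(x))$ lie in $\cA$.
Differentiating the functional at $\varepsilon=0$ gives \eqref{eq:weak}.

Next let $\Phi_\varepsilon$ be the flow of a compactly supported vector field $Y$ on $M$.
The maps $v\circ\Phi_\varepsilon$ lie in $\cA$, and $(v\circ\Phi_\varepsilon-v)/\varepsilon\to dv(Y)$ in $L^2$.
A change of variables gives
\[
\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}E(v\circ\Phi_\varepsilon)=\int_M\langle dv\circ\nabla Y,dv\rangle-\frac12|dv|^2\Div Y .
\]
Since $dv(Y)$ is tangent along $v$, minimality yields \eqref{eq:stat}.
\end{proof}

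\subsection{Stability and convergence}

\subsubsection{Interpolations}

For $t=(j-1)h+s$ with $0<s\le h$, define
\[
\bar u_h(t):=u_h^j,\qquad \hat u_h(t):=u_h^{j-1}+\frac sh\,(u_h^j-u_h^{j-1}).
\]
We also use De Giorgi's variational interpolation \cite[Chapter 3]{AGS}.
Let $\tilde u_h(t)$ be any minimizer of $(\mathrm{VP};s,u_h^{j-1})$, and put
\[
\gamma_h(t):=\|\tilde u_h(t)-u_h^{j-1}\|/s .
\]
All three interpolations are set equal to $u_0$ at $t=0$.
By Proposition~\ref{prop:step}, the maps $\bar u_h(t)$ and $\tilde u_h(t)$ are stationary for $t>0$.
Their tensions have $L^2$ norms at most $\|\partial_t\hat u_h(t)\|$ and $\gamma_h(t)$, respectively.
At the nodes, $\partial_t\hat u_h$ denotes the left derivative.

\subsubsection{Discrete energy dissipation}

The following estimate is standard \cite{AGS}. We include its short proof.

\begin{proposition}[Energy dissipation]\label{prop:energy}
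For every $J\ge1$,
\begin{equation}\label{eq:DEI}
E(u_h^J)+\frac12\int_0^{Jh}\big(\|\partial_t\hat u_h\|^2+\gamma_h^2\big)\,dt\le E_0 .
\end{equation}
At each time the three interpolations have energy at most $E_0$, and their mutual $L^2$ distances are at most $2\sqrt{2hE_0}$.
\end{proposition}

\begin{proof}
Fix $j$.
Let $m(s)$ be the minimum in $(\mathrm{VP};s,u_h^{j-1})$, and let $\delta(s)$ be the $L^2$ distance from $u_h^{j-1}$ to the chosen minimizer.
The function $m$ is concave in $1/s$, hence locally Lipschitz, and $m\le E(u_h^{j-1})$.
Moreover,
\[
m(s')\le m(s)+\frac{\delta(s)^2}{2}\Big(\frac1{s'}-\frac1s\Big),
\]
with equality at $s'=s$.
Thus $m'(s)=-\delta(s)^2/(2s^2)$ almost everywhere, which also shows that $\gamma_h$ is measurable.
Integration gives
\[
E(u_h^j)+\frac1{2h}\|u_h^j-u_h^{j-1}\|^2+\frac12\int_{(j-1)h}^{jh}\gamma_h^2\,dt\le E(u_h^{j-1}).
\]
Summing over $j$ proves \eqref{eq:DEI}.
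The other assertions follow from $m(s)\le E_0$ and the convexity of $E$ on $\RR^\ell$-valued maps.
\end{proof}

\subsubsection{Convergence}

We can now state the main result.

\begin{theorem}[Global existence]\label{thm:main}
Let $M$ be any Riemannian manifold of dimension $n\ge2$, let $N$ be complete, and let $u_0\in H^1_{\rm loc}(M;N)$ have finite energy.
Every sequence $h\to0$ has a subsequence along which
\[
\bar u_h(t)-u_0\rightharpoonup u(t)-u_0\quad\text{in }H_0^1\quad\text{for every }t\ge0,
\]
where $u$ is a dissipative weak solution of $(\mathrm{HMF};u_0)$.
If $t_j\to\infty$ and $u(t_j)\to u_\infty$ in $L^2_{\rm loc}$, then $u_\infty$ is weakly harmonic.
\end{theorem}

The proof rests on the following theorem, which is proved in Section~\ref{sec:compact}.

\begin{theorem}[Weak compactness]\label{thm:compact}
Let $N$ be complete, and let $u_k\in H^1_{\rm loc}(M;N)$ be stationary with tension $\tau_k$.
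Suppose that $u_k\rightharpoonup u$ in $H^1_{\rm loc}$ and $\tau_k\rightharpoonup\tau$ in $L^2_{\rm loc}$.
Then $u$ has tension $\tau$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: the limit.}
By \eqref{eq:DEI},
\[
\|\hat u_h(t)-\hat u_h(t')\|^2\le2E_0|t-t'| .
\]
Also, $\hat u_h(t)-u_0$ is bounded in $H^1_0$ on bounded time intervals.
A diagonal argument over rational times gives a subsequence with $\hat u_h(t)-u_0\rightharpoonup u(t)-u_0$ in $H_0^1$ for every $t$.
Along it, $\partial_t\hat u_h\rightharpoonup\partial_tu$ in $L^2(M\times(0,\infty))$.

By Proposition~\ref{prop:energy}, $\bar u_h(t)$ and $\tilde u_h(t)$ have the same weak limit, and they converge to it strongly in $L^2_{\rm loc}$.
Hence $u(t)\in\cA$, and $u$ has the required regularity and initial value.
As $u$ is an $N$-valued Sobolev map on $M\times(0,\infty)$, the field $\partial_tu$ is tangent along $u$.

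\emph{Step 2: the equation.}
Fix $\phi$, $X$ and $T$, and put
\[
\mathcal F(v):=\int_M\langle dv,d(\phi X(v))\rangle .
\]
This functional is bounded on $\{E\le E_0\}$.
By Proposition~\ref{prop:step},
\begin{equation}\label{eq:disc}
\mathcal F(\bar u_h(t))=-\int_M\phi\,\partial_t\hat u_h(t)\cdot X(\bar u_h(t)).
\end{equation}
The right-hand side converges weakly in $L^2(0,T)$ to $-\int_M\phi\,\partial_tu\cdot X(u)$.

For $A>0$ let $S_h:=\{t\in(0,T):\|\partial_t\hat u_h(t)\|\le A\}$.
We claim that, for every $t$,
\[
1_{S_h}(t)\,|\mathcal F(\bar u_h(t))-\mathcal F(u(t))|\to0 .
\]
Indeed, consider any subsequence with $t\in S_h$.
Along a further subsequence, the tensions of $\bar u_h(t)$ converge weakly to some $\tau$.
By Theorem~\ref{thm:compact}, $u(t)$ has tension $\tau$, so
\[
\mathcal F(\bar u_h(t))\to-\int_M\phi\,\tau\cdot X(u(t))=\mathcal F(u(t)).
\]
This proves the claim.

By \eqref{eq:DEI}, the complement of $S_h$ in $(0,T)$ has measure at most $2E_0/A^2$.
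Dominated convergence, followed by $A\to\infty$, gives $\mathcal F(\bar u_h)\to\mathcal F(u)$ in $L^1(0,T)$.
Thus \eqref{eq:disc} passes to the limit for almost every $t$.
Letting $\phi$ and $X$ run through countable families that are $C^1$-dense on the sets of compact exhaustions, we find that $u(t)$ has tension $\partial_tu(t)$ for almost every $t$.

\emph{Step 3: the energy inequality.}
Let $\gamma:=\liminf_h\gamma_h$. By Fatou's lemma, $\gamma\in L^2(0,\infty)$.
For almost every $t$, apply Theorem~\ref{thm:compact} to $\tilde u_h(t)$ along a subsequence with $\gamma_h(t)\to\gamma(t)$ and weakly convergent tensions.
Since the tension of $u(t)$ is unique, we obtain $\|\partial_tu(t)\|\le\gamma(t)$.
Lower semicontinuity in \eqref{eq:DEI} gives, for every $t$,
\[
E(u(t))+\frac12\int_0^t\big(\|\partial_tu\|^2+\gamma^2\big)\,ds\le E_0 ,
\]
and \eqref{eq:EI} follows.

\emph{Step 4: large times.}
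Choose $s_j\in[t_j,t_j+1]$ with $\gamma(s_j)\to0$.
By \eqref{eq:EI}, $\|u(s_j)-u(t_j)\|\to0$.
Let $(K_j)$ be a compact exhaustion of $M$.
Choose $h_j$ so that
\[
\gamma_{h_j}(s_j)\le\gamma(s_j)+1/j,\qquad\|\tilde u_{h_j}(s_j)-u(s_j)\|_{L^2(K_j)}\le1/j .
\]
The stationary maps $\tilde u_{h_j}(s_j)$ converge weakly to $u_\infty$ in $H^1_{\rm loc}$, and their tensions tend to zero.
Theorem~\ref{thm:compact} shows that $u_\infty$ is weakly harmonic.
\end{proof}

\begin{remark}
If $M$ is the interior of a compact manifold with nonempty boundary, Poincar\'e's inequality shows that every sequence $t_j\to\infty$ has a subsequence along which $u(t_j)$ converges in $L^2$.
We do not claim that $u(t)$ or $u_\infty$ is stationary.
Weak limits can lose that property even for compact targets \cite{DLL}.
\end{remark}

\section{Compactness of stationary maps}\label{sec:compact}

Theorem~\ref{thm:compact} is local on $M$.
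We work in a chart whose image contains the closed Euclidean ball $\overline B_2\subset\RR^n$.
By a partition of unity, it suffices to prove \eqref{eq:weak} for $\phi\in C_c^\infty(B_1)$.
The notations $B_s(x)$ and $dx$, and the gradients in integrals against $dx$, are Euclidean.

\subsection{Logarithmic decay of the scaled energy}

Let $G$ be the fundamental solution of $1-\Delta$ on $\RR^n$ that decays at infinity.
It is positive, and continuous away from the origin.
Near the origin it is comparable to $|x|^{2-n}$ if $n\ge3$ and to $\log(1/|x|)$ if $n=2$.

\begin{proposition}\label{prop:log}
Let $u$ be stationary with tension $\tau$, and set
\[
f:=1_{B_2}\big(|du|^2+|\tau|^2\big),\qquad w:=G*f .
\]
There are constants $C$ and $s_0\in(0,1/2)$, depending only on $g$ and the chart, such that
\begin{equation}\label{eq:log}
s^{2-n}\int_{B_s(z)}|\nabla u|^2\,dx\le\frac{C\,w(z)}{|\log s|}\qquad(z\in\overline B_1,\ 0<s\le s_0).
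\end{equation}
Moreover, $w$ is lower semicontinuous, and for $\lambda>0$ the function $\zeta:=\min\{w/\lambda,1\}$ satisfies
\begin{equation}\label{eq:cap}
\|\zeta\|_{H^1(\RR^n)}^2\le\|f\|_{L^1(\RR^n)}/\lambda .
\end{equation}
\end{proposition}

\begin{proof}
Fix $z\in\overline B_1$.
Let $\rho$ be the geodesic distance from $z$, and put
\[
\mu(r):=\int_{\{\rho<r\}}|du|^2+|\tau|^2 .
\]
There is $r_0\in(0,1/2)$, independent of $z$, with the following properties.
The set $\{\rho\le r_0\}$ is a compact subset of $B_2$.
On it, $\rho^2$ is smooth, $\rho(x)$ is comparable to $|x-z|$, and $\nabla(\rho\nabla\rho)=\mathrm{Id}+O(\rho^2)$.

We begin with the usual monotonicity computation \cite{Price}.
Let $\eta$ be smooth and nonincreasing, with $\eta=1$ on $[0,1/2]$ and $\eta=0$ on $[1,\infty)$.
For $r\le r_0$ set
\[
\Theta(r):=r^{2-n}\int_M\eta(\rho/r)\,|du|^2 .
\]
Insert $Y=\eta(\rho/r)\rho\nabla\rho$ in \eqref{eq:stat}.
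With $\eta$ and $\eta'$ evaluated at $\rho/r$, we get
\[
\int_M\Big((n-2)\eta+\frac\rho r\eta'\Big)|du|^2
\le2\int_M\frac\rho r\,\eta'\,|du(\nabla\rho)|^2+Cr\mu(r)\le Cr\mu(r).
\]
The left-hand side equals $-r^{n-1}\Theta'(r)$. Hence $\Theta'(r)\ge-Cr^{2-n}\mu(r)$.

By Fubini's theorem and the behavior of $G$,
\[
W:=\int_0^{r_0}r^{2-n}\mu(r)\,\frac{dr}r\le Cw(z).
\]
For $s\le r\le\sqrt s\le r_0$, integrating the bound on $\Theta'$ gives
\[
\Theta(s)\le r^{2-n}\mu(r)+C\sqrt s\,W .
\]
Average this over $r\in(s,\sqrt s)$ against $dr/r$, whose total mass is $\frac12|\log s|$.
We obtain
\[
\Theta(s)\le\Big(\frac2{|\log s|}+C\sqrt s\Big)W\le\frac{Cw(z)}{|\log s|}.
\]
Comparing geodesic and Euclidean balls proves \eqref{eq:log}.

Lower semicontinuity of $w$ follows from Fatou's lemma.
For \eqref{eq:cap}, let $f_j:=\min\{f,j\}$ and $w_j:=G*f_j\in H^2(\RR^n)$.
Testing $(1-\Delta)w_j=f_j$ with $\min\{w_j,\lambda\}$ gives
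\[
\|\min\{w_j,\lambda\}\|_{H^1}^2\le\lambda\|f\|_{L^1}.
\]
Since $w_j\uparrow w$, this yields \eqref{eq:cap}.
\end{proof}

\subsection{A div--curl lemma}

We use the following consequence of the theorem of Coifman, Lions, Meyer and Semmes \cite{CLMS} and of $\mathcal H^1$--BMO duality \cite{FS}.
If $Z\in L^2(\RR^n;\RR^n)$ is divergence free, $a\in H^1(\RR^n)$ and $b\in L^\infty(\RR^n)$, then
\begin{equation}\label{eq:CLMS}
\Big|\int b\,Z\cdot\nabla a\,dx\Big|\le C_n\,[b]_{\rm BMO}\,\|Z\|_{L^2}\|\nabla a\|_{L^2}.
\end{equation}
The use of this inequality together with monotonicity goes back to Evans \cite{Evans}.
Here we control the oscillation only on balls centered in a closed set, which may have empty interior.

Write $A_rv(x)$ for the mean of $v$ over $B_r(x)$.
The next lemma is proved in Appendix~\ref{sec:bmo}.

\begin{lemma}\label{lem:bmo}
Let $F\subset\RR^n$ be compact, let $r,\varepsilon>0$, and let $v\in H^1(\RR^n)\cap L^\infty$ satisfy
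\[
s^{2-n}\int_{B_s(z)}|\nabla v|^2\,dx\le\varepsilon^2\qquad(z\in F,\ 0<s\le6r).
\]
Then there is $b\in L^\infty(\RR^n)$ with $b=v-A_rv$ on $F$ and $[b]_{\rm BMO}\le C_n\varepsilon$.
\end{lemma}

\begin{proposition}\label{prop:divcurl}
Let $a_k\rightharpoonup a$ and $v_k\rightharpoonup v$ in $H^1(\RR^n)$, where both sequences are bounded in $L^\infty$ and supported in a fixed ball.
Let $Z_k\rightharpoonup Z$ in $L^2(\RR^n;\RR^n)$, with $\Div Z_k=0$.
Suppose that $a_k=0$ almost everywhere outside a compact set $F_k$, and that
\[
\varepsilon(r)^2:=\sup_k\ \sup_{z\in F_k}\ \sup_{s\le6r}\ s^{2-n}\int_{B_s(z)}|\nabla v_k|^2\,dx\longrightarrow0\quad\text{as }r\to0 .
\]
Then
\[
\int a_kZ_k\cdot\nabla v_k\,dx\longrightarrow\int aZ\cdot\nabla v\,dx .
\]
\end{proposition}

\begin{proof}
The product $a_k(v_k-A_rv_k)$ lies in $H^1(\RR^n)$, so its gradient is orthogonal to $Z_k$.
Also, $\nabla a_k=0$ almost everywhere outside $F_k$.
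Lemma~\ref{lem:bmo} and \eqref{eq:CLMS} therefore give
\[
\Big|\int a_kZ_k\cdot\nabla(v_k-A_rv_k)\,dx\Big|
=\Big|\int(v_k-A_rv_k)\,Z_k\cdot\nabla a_k\,dx\Big|\le C\varepsilon(r),
\]
with $C$ independent of $k$ and $r$.

For fixed $r$, the functions $\nabla A_rv_k=A_r\nabla v_k$ are uniformly bounded and converge pointwise to $A_r\nabla v$.
Since $a_k\to a$ in $L^2$, we have $a_kA_r\nabla v_k\to aA_r\nabla v$ in $L^2$.
Hence
\[
\limsup_k\Big|\int a_kZ_k\cdot\nabla v_k\,dx-\int aZ\cdot A_r\nabla v\,dx\Big|\le C\varepsilon(r).
\]
Finally, $A_r\nabla v\to\nabla v$ in $L^2$ as $r\to0$.
\end{proof}

\subsection{Localization in the target}

Fix $L\ge1$.
Choose a smooth compactly supported map $\pi_L$ from $\RR^\ell$ to the symmetric matrices, with $\pi_L=\pi$ on $N\cap\{|y|\le2L\}$.
For $u\in H^1(B_2;N)$ set
\[
\Pi:=\pi_L(u),\qquad\Omega[u]:=\Pi\,d\Pi-d\Pi\,\Pi .
\]
This is a truncated form of Rivi\`ere's antisymmetric potential \cite{Riviere,RS}.
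It takes values in $\mathfrak{so}(\ell)$ and satisfies $|\Omega[u]|\le C_L|du|$.
We will need no information on the size of $C_L$.

On $\{|u|<2L\}$ we have $\Pi\,du=du$ and $\Pi^2=\Pi$, hence also $\Pi\,d\Pi\,\Pi=0$.
Therefore
\begin{equation}\label{eq:alg}
\langle du,d(\Pi\xi)\rangle=\langle du,d\xi+\Omega[u]\xi\rangle\quad\text{almost everywhere}
\end{equation}
whenever $\xi\in H^1\cap L^\infty$ vanishes on $\{|u|\ge2L\}$.
If $u$ has tension $\tau$ and such a $\xi$ has compact support in $B_2$, Lemma~\ref{lem:test} applied to $\Pi\xi$ gives
\begin{equation}\label{eq:gaugeform}
\int_{B_2}\langle du,d\xi+\Omega[u]\xi\rangle+\tau\cdot\xi=0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
We may pass to subsequences freely, and so assume that $u_k\to u$ almost everywhere in $B_2$.
Then $u$ takes values in $N$.
Since $\pi(u_k)\to\pi(u)$ almost everywhere and boundedly, $\tau$ is tangent along $u$.

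Below, $C$ depends only on $g$, the chart and the bound for $\int_{B_2}|du_k|^2+|\tau_k|^2$.
In particular, it is independent of $L$, of the parameter $\lambda$ introduced in Step~2, and of the geometry of $N$.
We take limits in the order $k\to\infty$, $\lambda\to\infty$, $L\to\infty$.

\emph{Step 1: the gauge.}
Fix $L$, and write $\Omega_k:=\Omega[u_k]$ and $\Omega:=\Omega[u]$.
Then $\Omega_k\rightharpoonup\Omega$ in $L^2(B_2)$.
Following \cite{Helein,Schikorra}, let $P_k$ minimize
\[
\int_{B_2}|dP+\Omega_kP|^2\quad\text{over }P\in H^1(B_2;SO(\ell)).
\]
A minimizer exists by the direct method.
Put $\omega_k:=P_k^\top(dP_k+\Omega_kP_k)$, which takes values in $\mathfrak{so}(\ell)$.
Comparison with $P=\mathrm{Id}$ shows that $\omega_k$ and $dP_k$ are bounded in $L^2$, for fixed $L$.

For smooth $\alpha\colon\RR^n\to\mathfrak{so}(\ell)$, the variation $P_ke^{\varepsilon\alpha}$ gives $\int_{B_2}\langle\omega_k,d\alpha\rangle=0$.
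No boundary condition is imposed on $\alpha$.
Consequently the vector fields
\[
Z_k^{jl}:=1_{B_2}\sqrt{\det g}\;g^{-1}\omega_k^{jl}\qquad(1\le j,l\le\ell)
\]
are divergence free on all of $\RR^n$.
Along a subsequence, $P_k\to P$ weakly in $H^1$ and almost everywhere, with $P\in SO(\ell)$.
It follows that
\begin{equation}\label{eq:omega}
\omega_k\rightharpoonup\omega:=P^\top(dP+\Omega P)\quad\text{in }L^2(B_2).
\end{equation}

\emph{Step 2: the test field.}
Fix $\lambda>0$.
Let $w_k$ and $\zeta_k$ be the functions that Proposition~\ref{prop:log} assigns to $u_k$.
Along a further subsequence, $\zeta_k\to\zeta$ weakly in $H^1$ and almost everywhere, with
\[
0\le\zeta\le1,\qquad\|\zeta\|_{H^1}^2\le C/\lambda .
\]
The limits $P$ and $\omega$ do not depend on $\lambda$.

Given $\psi\in C_c^\infty(B_1;\RR^\ell)$, we use in \eqref{eq:gaugeform} the field
\[
\xi_k:=c_kP_k\psi,\qquad c_k:=(1-\zeta_k)\,\chi_L(u_k).
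\]
Since $d\xi_k+\Omega_k\xi_k=P_k\psi\,dc_k+c_kP_k(d\psi+\omega_k\psi)$, we obtain
\begin{equation}\label{eq:split}
\mathrm I_k+\mathrm{II}_k+\mathrm{III}_k=0,
\end{equation}
where
\begin{align*}
\mathrm I_k&:=\int_{B_2}c_k\big(\langle du_k,P_k\,d\psi\rangle+\tau_k\cdot P_k\psi\big),\\
\mathrm{II}_k&:=\int_{B_2}c_k\langle du_k,P_k\omega_k\psi\rangle,\\
\mathrm{III}_k&:=\int_{B_2}\langle du_k,P_k\psi\,dc_k\rangle .
\end{align*}

\emph{Step 3: the three terms.}
The functions $c_kP_k$ converge almost everywhere and boundedly to $cP$, where $c:=(1-\zeta)\chi_L(u)$.
Thus $\mathrm I_k$ converges to the same expression without the index $k$.

To treat $\mathrm{II}_k$, choose $\beta\in C_c^\infty(B_2)$ with $\beta=1$ on $B_{3/2}$.
Choose also $\sigma\in C_c^\infty(\RR^\ell;\RR^\ell)$ with $\sigma(y)=y$ for $|y|\le2L$.
Then
\[
\mathrm{II}_k=\sum_{i,j,l}\int a_k^{ijl}\,Z_k^{jl}\cdot\nabla v_k^i\,dx,
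\qquad a_k^{ijl}:=c_kP_k^{ij}\psi^l,\quad v_k^i:=\beta\,\sigma^i(u_k).
\]
For fixed $L$, $\lambda$ and $\psi$, the sequences $a_k^{ijl}$ and $v_k^i$ are bounded in $H^1\cap L^\infty$.
They converge almost everywhere, hence weakly in $H^1$, to the corresponding expressions without the index $k$.
The function $a_k^{ijl}$ vanishes outside the compact set
\[
F_k:=\{z\in\overline B_1:w_k(z)\le\lambda\}.
\]
For $z\in F_k$ and $s\le s_0$, estimate \eqref{eq:log} gives
\[
s^{2-n}\int_{B_s(z)}|\nabla v_k^i|^2\,dx\le\frac{C\|\nabla\sigma\|_\infty^2\,\lambda}{|\log s|}.
\]
Proposition~\ref{prop:divcurl} applies, and $\mathrm{II}_k\to\int_{B_2}c\,\langle du,P\omega\psi\rangle$.

The term $\mathrm{III}_k$ contains no derivative of $P_k$, and $|P_k\psi|=|\psi|$.
By \eqref{eq:chi}, we have $|dc_k|\le2L^{-1}|du_k|+|d\zeta_k|$.
Together with \eqref{eq:cap}, this gives
\[
|\mathrm{III}_k|\le C\big(L^{-1}+\lambda^{-1/2}\big)\|\psi\|_\infty .
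\]

\emph{Step 4: removal of the cutoffs.}
Letting $k\to\infty$ in \eqref{eq:split}, we find
\[
\Big|\int_{B_2}(1-\zeta)\chi_L(u)\big(\langle du,P(d\psi+\omega\psi)\rangle+\tau\cdot P\psi\big)\Big|
\le C\big(L^{-1}+\lambda^{-1/2}\big)\|\psi\|_\infty .
\]
On the left, only $\zeta$ depends on $\lambda$, and $1-\zeta$ multiplies an integrable function.
As $\lambda\to\infty$, the functions $\zeta$ tend to zero in measure and remain bounded.
Hence
\[
\Big|\int_{B_2}\chi_L(u)\big(\langle du,P(d\psi+\omega\psi)\rangle+\tau\cdot P\psi\big)\Big|\le\frac CL\|\psi\|_\infty .
\]
Mollification does not increase the supremum norm.
The inequality therefore extends to all $\psi\in H^1\cap L^\infty$ with compact support in $B_1$.

Now let $\xi=\phi X(u)$ with $\phi\in C_c^\infty(B_1)$, and suppose that $L$ is so large that $\operatorname{supp}X\subset\{|y|<L\}$.
Take $\psi=P^\top\xi$, so that $\|\psi\|_\infty=\|\xi\|_\infty$.
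By \eqref{eq:omega},
\[
P(d\psi+\omega\psi)=d\xi+\Omega\xi .
\]
Moreover $\Pi\xi=\xi$, and both $\xi$ and $d\xi$ vanish almost everywhere on $\{\chi_L(u)\ne1\}$.
Using \eqref{eq:alg}, we arrive at
\[
\Big|\int_{B_2}\langle du,d\xi\rangle+\tau\cdot\xi\Big|\le\frac CL\|\xi\|_\infty .
\]
The left-hand side does not depend on $L$, so it is zero.
\end{proof}

\begin{remark}[Two-dimensional domains]
Stationarity was used only to bound $\Theta'$ from below.
For $n=2$ the function $\Theta$ is nondecreasing for every map.
In that dimension, Theorem~\ref{thm:compact} holds without the stationarity assumption.
\end{remark}

\section{Comparison with classical solutions}\label{sec:ws}

We use the relative energy method, as in \cite{DS,KMS} for related sphere-valued flows.
A cutoff in the target is needed because the weak solution may be unbounded.

\begin{theorem}[Weak--strong uniqueness]\label{thm:ws}
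Let $M$ be closed and $N$ complete.
Let $v$ be a smooth solution of $(\mathrm{HMF};u_0)$ on $M\times[0,T]$, and let $u$ be a dissipative weak solution.
Then $u=v$ on $[0,T]$.
\end{theorem}

\begin{proof}
Put $z:=u-v$ and $\nu:=\Delta_gv-\partial_tv$. Then $\pi(v)\nu=0$.
Choose $L\ge1+\max|v|$, and extend $Q:=\chi_L\pi$ to a smooth compactly supported map on $\RR^\ell$.
Set
\[
\theta:=(Q(u)-Q(v))\,\partial_tv=Q(u)\partial_tv-\partial_tv .
\]
Constants in this proof depend on $v$ and $Q$.
Since $\chi_L(u)=1$ wherever $|z|\le1$, and since $Q(v)\nu=0$, we have
\begin{equation}\label{eq:bounds}
|\theta|+|\pi(u)\nu|\le C|z|,\qquad|d\theta|\le C(|z|+|dz|),\qquad0\le1-\chi_L(u)\le|z|^2 .
\end{equation}

The function $\int_M\langle du,dv\rangle=-\int_Mu\cdot\Delta_gv$ is absolutely continuous in time and equals $2E_0$ at $t=0$.
Combining its derivative with \eqref{eq:EI} and the energy identity for $v$, we obtain
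\[
\frac12\|dz(t)\|^2\le\int_0^t\!\!\int_M\Big(\partial_tu\cdot(\partial_tv+\nu)-\langle du,d\partial_tv\rangle-|\partial_tu|^2-|\partial_tv|^2\Big).
\]
By Lemma~\ref{lem:test}, we may test the equation for $u$ with $Q(u)\partial_tv=\partial_tv+\theta$.
This gives
\[
\frac12\|dz(t)\|^2+\int_0^t\|\partial_tz\|^2\le\int_0^t\!\!\int_M\Big(\partial_tu\cdot\nu+\langle du,d\theta\rangle+\partial_tu\cdot\theta\Big).
\]
Next we use the two identities
\begin{gather*}
\int_M\langle dv,d\theta\rangle+\partial_tv\cdot\theta=-\int_M\nu\cdot Q(u)\partial_tv,\\
\partial_tu\cdot\nu=\partial_tz\cdot\pi(u)\nu+\nu\cdot\pi(u)\partial_tv .
\end{gather*}
They show that the right-hand side of the last inequality equals
\[
\int_0^t\!\!\int_M\Big(\partial_tz\cdot(\pi(u)\nu+\theta)+\langle dz,d\theta\rangle+(1-\chi_L(u))\,\nu\cdot\pi(u)\partial_tv\Big).
\]
By \eqref{eq:bounds} and Young's inequality,
\[
\|dz(t)\|^2+\int_0^t\|\partial_tz\|^2\le C\int_0^t\big(\|z\|^2+\|dz\|^2\big).
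\]
Since $\|z(t)\|^2\le T\int_0^t\|\partial_tz\|^2$, Gronwall's lemma yields $z=0$.
\end{proof}

In particular, on a closed domain the whole family $\bar u_h$ converges to the classical solution up to its first singular time.

\appendix
\section{About the BMO estimate}\label{sec:bmo}

We prove Lemma~\ref{lem:bmo}. Here $C$ depends only on $n$, and we may assume that $F$ is nonempty.
With the convention $A_0v=v$, define
\[
\delta(x):=\min\{\dist(x,F),r\},\qquad\tilde v(x):=A_{\delta(x)}v(x),\qquad b:=\tilde v-A_rv .
\]
The function $b$ is bounded and measurable.
It equals $v-A_rv$ on $F$ and vanishes where $\dist(\cdot,F)\ge r$.
If $D$ is a ball centered in $F$ with radius at most $6r$, and $v_D$ is the mean of $v$ on $D$, then Poincar\'e's inequality gives
\begin{equation}\label{eq:poinc}
\int_D|v-v_D|^2\,dx\le C\varepsilon^2|D| .
\end{equation}

Let $B=B_t(x_0)$ with $t\le r$.
Put $d_0:=\dist(x_0,F)$, and choose $z\in F$ with $|x_0-z|=d_0$.
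If $d_0\ge2r$, then $b=0$ on $B$.
Assume $d_0<2r$, and set
\[
D:=B_{4r}(z),\qquad D':=B_{2(d_0+t)}(z).
\]
Both balls satisfy \eqref{eq:poinc}.
For $x\in B$ we have $B_r(x)\subset D$, so $|A_rv-v_D|\le C\varepsilon$ on $B$.
We also have $x\in D'$ and $B_{\delta(x)}(x)\subset D'$. There are two cases.

If $t\le d_0/2$, then $\delta\ge d_0/2$ on $B$, while the radius of $D'$ is at most $3d_0$.
Hence $|\tilde v-v_{D'}|\le C\varepsilon$ on $B$.

If $t>d_0/2$, then $|D'|\le6^n|B|$.
Almost everywhere on $B$, the function $|\tilde v-v_{D'}|$ is bounded by the Hardy--Littlewood maximal function of $1_{D'}(v-v_{D'})$.
The maximal theorem in $L^2$ and \eqref{eq:poinc} give $\int_B|\tilde v-v_{D'}|\,dx\le C\varepsilon|B|$.

In both cases,
\[
\int_B|b-(v_{D'}-v_D)|\,dx\le C\varepsilon|B| ,
\]
which is the required bound on balls of radius at most $r$.

When $t=r$, the concentric balls $D$ and $D'$ have comparable radii, so $|v_{D'}-v_D|\le C\varepsilon$.
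Thus $\int_B|b|\,dx\le C\varepsilon|B|$ for every ball of radius $r$.
A ball of radius $t>r$ is covered by $C(t/r)^n$ such balls, so the same bound holds for it.
This proves $[b]_{\rm BMO}\le C\varepsilon$. \qed

\end{document}
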